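\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newtheorem{conj}[prop]{Conjecture}
\def\p{\partial}
\def\ddc{dd^c}
\def\tr{\operatorname{tr}}
\def\dist{\operatorname{dist}}
\def\cH{\mathcal H}
\def\cM{\mathcal M}
\def\cS{\mathcal S}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cL{\mathcal L}

\begin{document}
\title{The singular set and the limiting energy of the $J$-flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsection{Introduction and main theorem}

Let $(V^n,\omega_0)$ be a compact connected K\"ahler manifold, $n\ge2$, and let $\chi$ be a second K\"ahler form. Put $\alpha=[\omega_0]$, $\beta=[\chi]$, $\ddc=i\p\bar\p$ and $\omega_\varphi=\omega_0+\ddc\varphi$. On the space $\cH$ of smooth $\varphi$ with $\omega_\varphi>0$ we consider the $J$-flow
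\begin{equation}\label{flow}
\frac{\p\varphi}{\p t}=c-\sigma,\qquad \sigma=\tr_{\omega_\varphi}\chi,\qquad c=\frac{n\,\alpha^{n-1}\beta}{\alpha^n}.
\end{equation}
X.~X.~Chen \cite{Ch} proved that this flow exists for all time, and that it converges if $\chi$ has nonnegative bisectional curvature. In general there is no smooth critical metric. The strongest general result is due to J.~Liu \cite{Liu}. The flow always converges to a canonical current $T\in\alpha$, smoothly outside some proper analytic set, and there $\tr_T\chi$ equals a constant $\zeta\le c$.

When $\zeta<c$, part of the volume disappears into the singularities. Three questions remain. How much energy is lost? Where exactly does smooth convergence fail? Is the limit space a modification of $V$? We answer them with no hypothesis on curvature or stability. The function $\cM$ below is defined by intersection numbers in (\ref{M}).

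\begin{theo}\label{main}
Let $\omega_t=\omega_{\varphi(t)}$ solve (\ref{flow}) with arbitrary smooth initial data.
\begin{enumerate}
\item The distribution $(\sigma_t)_*\omega_t^n$ of the trace converges to the measure $\nu=\cM''$, which depends only on $\alpha$ and $\beta$. For every convex $\Phi:\mathbb R\to\mathbb R$,
\[
\lim_{t\to\infty}\int_V\Phi(\sigma_t)\,\omega_t^n=\inf_{\varphi\in\cH}\int_V\Phi(\sigma_\varphi)\,\omega_\varphi^n=\int\Phi\,d\nu .
\]
The measure $\nu$ is carried by $[\zeta,\infty)$, and $\nu(\{\zeta\})$ is the volume of the smooth part of $T$.
\item There is a proper analytic set $Z\subset V$, depending only on $\alpha$ and $\beta$, such that $\omega_t\to T$ in $C^\infty_{loc}(V\setminus Z)$, while
\[
\lim_{t\to\infty}\ \sup_U\ \tr_\chi\omega_t=\infty\qquad\text{for every open set $U$ meeting $Z$.}
\]
The set $Z$ is exactly the locus where $T$ is not smooth.
\item There is a toric fourfold with K\"ahler forms $\omega_0,\chi$ for which the metric completion of $(V\setminus Z,T)$ is not a modification of $V$.
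\end{enumerate}
\end{theo}

In part 3 we mean that no homeomorphism from a modification $\pi:\tilde V\to V$ onto the completion agrees with $\pi$ over the complement of a proper analytic set.

\subsection{Setup of notations}

Call $L$ a \emph{test class} if it is a K\"ahler class of the form $\pi^*\alpha-[D]$, where $\pi:V'\to V$ is a smooth modification and $D$ is an effective real divisor. Suppressing pull-backs, put
\begin{equation}\label{M}
\zeta=\inf_L\frac{nL^{n-1}\beta}{L^n},\qquad
\cM(a)=\sup_L\ \big(aL^n-nL^{n-1}\beta\big)_+ .
\end{equation}
The number $\zeta$ is the minimal slope of \cite{DMS}; allowing big and nef $L$ does not change it \cite{Liu}. Since $0<L^n\le\alpha^n$, the function $\cM$ is finite and convex. It vanishes for $a\le\zeta$ and is strictly increasing on $[\zeta,\infty)$.

For a positive $(1,1)$-form $A$, let $\mu_1\le\dots\le\mu_n$ be the eigenvalues of $\chi$ with respect to $A$. Set
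\[
Q(A)=\mu_1+\dots+\mu_n,\qquad P(A)=\mu_2+\dots+\mu_n .
\]
We write $Q_\chi$ when the reference form matters. Both functions are convex and decreasing in $A$, and convex and increasing in $A^{-1}$. If $w$ is $\omega_0$-psh and $F\in\{P,Q\}$, then $F(\omega_w)\le a$ means that the absolutely continuous part $(\omega_w)_{ac}$ satisfies this inequality almost everywhere.

We say that $w$ has \emph{analytic singularities} if locally $w=b\log\sum|f_j|^2+O(1)$, with $b>0$ and finitely many holomorphic $f_j$, and if $w$ is smooth off its poles.

\begin{defi}
A \emph{strict subsolution} is an $\omega_0$-psh function $w$ with $P(\omega_w)\le\zeta-\delta$ for some $\delta>0$. Let $\cS$ be the set of strict subsolutions with analytic singularities, and put
\[
Z=\bigcap_{\psi\in\cS}\{\psi=-\infty\}.
\]
\end{defi}

Part 3 of Theorem \ref{main} disproves the following expectation.

\begin{conj}[Datar--Mete--Song {\cite[\S1.2]{DMS}}]
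The metric completion of $(V\setminus Z,T)$ is a modification of $V$.
\end{conj}

The same authors predict that the infimum of the energy $\int\sigma^2\omega_\varphi^n$ is the energy of $T$ plus contributions from the exceptional set of this modification. Part 1 gives an identity of this kind which needs no such modification:
\[
\inf_{\cH}\int_V\sigma^2\omega_\varphi^n=\zeta^2\int_{V\setminus Z}T^n+\int_{(\zeta,\infty)}a^2\,d\nu(a).
\]
We do not construct the bubbles carrying the last term, nor the Gromov--Hausdorff limit of the flow.

\medskip
\noindent{\bf Historic remarks}: The flow goes back to Donaldson \cite{Do} and Chen \cite{Ch}. Song and Weinkove \cite{SW} characterized smooth convergence by a cone condition. The numerical criterion conjectured in \cite{LS} was proved in \cite{GC,DP,So}. In the unstable case the limiting energy had been computed under Calabi symmetry \cite{LS,DMS}. Part 1 is a general formula, in the spirit of Atiyah and Bott.

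In the semistable case $\zeta=c$, Fang and Ma \cite{FM} identified the singular set of $T$ with the numerical null locus; see also \cite{Liu}. For $\zeta<c$ it was known to be \emph{contained} in an analytic set \cite{Liu}. Our proof of part 2 follows the extension and gluing scheme of Collins and Tosatti \cite{CT}. The new difficulty is that $T$ itself has poles, which need not be analytic.

\section{Summary of the results that we use}

Let $h^{i\bar j}=g^{i\bar l}\chi_{k\bar l}g^{k\bar j}$, where $g$ is the metric of $\omega_\varphi$, and let $\cL=\p_t-h^{i\bar j}\p_i\p_{\bar j}$.

\medskip
\noindent{\bf Theorem A} \cite{Ch,We,SW}. {\it The flow exists for all time. Along it $\max\sigma$ does not increase, $\min\sigma$ does not decrease, and $\cL\log\tr_\chi\omega_t\le C$. Any two solutions stay at bounded distance in $C^0$.}

\medskip
\noindent{\bf Theorem B} (Liu \cite{Liu}). {\it
\begin{enumerate}
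\item In every dimension $n\ge1$, the least $a$ for which some $\omega_0$-psh function $w$ has $Q(\omega_w)\le a$ is $\zeta$. For $a=\zeta$ the current $T=\omega_u$ is unique, and $Q(T)=\zeta$ almost everywhere.
\item Normalize $\sup u=0$. Every solution of (\ref{flow}) satisfies $\varphi(t)-\sup\varphi(t)\to u$ in $L^1$.
\item A strict subsolution exists.
\end{enumerate}}

\noindent{\bf Theorem C} (G.~Chen \cite{GC}). {\it Let $\chi,\tilde\chi$ be cohomologous K\"ahler forms, and let $\theta$ be a K\"ahler form with $Q_{\tilde\chi}(\theta)<a$. Then $[\theta]$ contains a K\"ahler form $\theta'$ with $Q_\chi(\theta')\le a$.}

\medskip
Indeed, the hypothesis gives the uniform numerical inequalities of \cite{GC}. Under them, $Q_\chi(\theta')+f\chi^n/\theta'^n=a$ is solvable with a constant $f\ge0$.

\medskip
\noindent{\bf Theorem D}. {\it Let $\omega$ be a K\"ahler form on a compact $n$-manifold. For $\omega$-psh $w$, let $m(w)=\int\langle(\omega+\ddc w)^n\rangle$ be the non-pluripolar mass.
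\begin{enumerate}
\item {\rm\cite{WN}} If $w_1\le w_2+C$, then $m(w_1)\le m(w_2)$.
\item {\rm\cite[Lemma 4.3]{DDL2}} If $w_1\le w_2$, $b>1$ and $m(w_1)>(1-b^{-n})m(w_2)$, then some $\omega$-psh $w'$ satisfies $w'+(b-1)w_2\le bw_1$.
\item {\rm\cite{DNT}} If $w\le0$, then $\langle(\omega+\ddc w)^n\rangle=\omega^n$ on $\{w=0\}$.
\item {\rm\cite[Theorem 3.8]{DDL1}} Let $s$ be $\omega$-psh, and let $w$ be the upper envelope of the $\omega$-psh functions that are $\le0$ and $\le s+O(1)$. Then $\langle(\omega+\ddc w)^n\rangle$ is carried by $\{w=0\}$.
\end{enumerate}}

\section{General preparation}

By Jensen's inequality and differentiation of measures, $F(\omega_w)\le a$ holds if and only if the mollifications of local potentials satisfy $F\le a+o(1)$. So the condition is preserved by $L^1$ limits, convex combinations, maxima, regularized maxima and upper envelopes. The bound on $Q$ passes to any submanifold on which $w\not\equiv-\infty$. Also, $F(A)\le a$ implies $A\ge\chi/a$, and hence $F(A-\tau\chi)\le a/(1-a\tau)$ for $0\le\tau<1/a$.

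We use the following \emph{patching} procedure. Fix a finite cover $\{U_i\}$ and smooth functions $-1\le\theta_i\le0$ with $\theta_i=-1$ near $\p U_i$, such that the interiors of the sets $\{\theta_i=0\}$ still cover. Suppose $F(\omega_{w_i})\le a$ on $U_i$ and $w_i\le w_j+\tau$ on overlaps, with $\tau$ small. Let $w$ be the regularized maximum, with parameter $\tau$, of the functions $w_i+4\tau\theta_i$. Then $w$ is globally defined, $w=w_i+O(\tau)$, and $F(\omega_w)\le a+C\tau$.

Measure distances with a fixed metric of injectivity radius $>1$. For $\omega_0$-psh $w$ and $\gamma>0$ put
\[
w_r(x)=\sup_{B(x,r)}w,\qquad w^{[\gamma]}=\inf_{0<r\le1}\big(w_r-\gamma\log r\big).
\]
The function $w_r(x)$ is continuous in $(x,r)$ for $0<r\le1$. The three circles theorem and the mean value inequality give the following facts, with $C$ depending only on $(V,\omega_0)$. The function $r\mapsto w_r(x)$ is within $C$ of a convex function of $\log r$, and
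\begin{equation}\label{doubling}
w_{2r}(x)\le w_r(x)+C,\qquad \frac1{|B(x,r)|}\int_{B(x,r)}w\ge w_r(x)-C .
\end{equation}
In particular, $w_r(x)$ changes by a bounded amount when $x$ moves by $O(r)$.

The next lemma refines Demailly's approximation \cite{De}. The preservation of $F$ is due to Liu \cite{Liu}. We give a proof because we need the two-sided bound.

\begin{lem}\label{bergman}
Suppose $F(\omega_w)\le a$. For large $m$ there is $w^m$ with analytic singularities such that
\[
F(\omega_{w^m})\le a+o(1),\qquad w-C_m\le w^m\le w^{[2n/m]}+C_m .
\]
Moreover, on a composition $\pi$ of blow-ups with smooth centers, $\pi^*\omega_{w^m}=\theta+[D]$ with $\theta$ smooth and $D\ge0$.
\end{lem}

\begin{proof}
On a coordinate ball let $v=w+g$ be a local potential of $\omega_w$, and let $K$ be the Bergman kernel on the diagonal for the weight $e^{-mv}$. Put $v^m=\frac1m\log K$. The two-sided bound for $v^m-g$ is that of \cite{De}.

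Suppose first that $v$ is smooth. Fix $z$, and let $f$ be the holomorphic function of norm one with $|f(z)|^2=K(z)$. It is orthogonal to all holomorphic functions vanishing at $z$. Let $\ell$ be affine with $\ell(z)=0$. Testing the extremal description of the Bergman metric on $\ell f$ gives $|d\ell|^2_{\ddc v^m(z)}\le m\|\ell f\|^2$. On the other hand, $\bar\ell f$ is orthogonal to all holomorphic functions, so H\"ormander's estimate gives
\[
m\|\ell f\|^2=m\|\bar\ell f\|^2\le\int|d\ell|^2_{\ddc v}\,dp,\qquad dp=|f|^2e^{-mv}dV .
\]
Thus $(\ddc v^m)^{-1}(z)\le\int(\ddc v)^{-1}dp$, and the probability measure $p$ has second moment $O(1/m)$ about $z$. Hence $F(\ddc v^m)\le a+Cm^{-1/2}$. For general $v$, mollify and pass to the decreasing limit.

By H\"ormander's estimate with an added pole $2n\log|\cdot-z|$, the value $K(z)$ changes by a bounded factor, independent of $m$, when the ball is replaced by a smaller ball of fixed radius about $z$. So the functions $v^m-g$ of different charts differ by $O(1/m)$ on a slightly shrunk cover, and we patch them. After principalizing the multiplier ideal of $mw$, each $v^m$ becomes the potential of one and the same divisor plus a smooth function. The regularized maximum keeps this form.
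\end{proof}

\begin{lem}\label{mass}
In Lemma \ref{bergman} let $F=Q$. Then $[\theta]$ is a limit of test classes $\pi^*\alpha-[D']$ with $D'\ge D$, and as $m\to\infty$
\[
a[\theta]^n-n[\theta]^{n-1}\beta\ \ge\ \int_V\big(a-Q(\omega_w)\big)(\omega_w)_{ac}^n-o(1).
\]
\end{lem}

\begin{proof}
Let $a_m\ge a$, $a_m\to a$, bound $Q(\omega_{w^m})$. We have $\theta\ge\pi^*\chi/a_m$, and $\pi^*\beta-\epsilon[E]$ is K\"ahler for a suitable exceptional $E\ge0$ and small $\epsilon>0$. This gives the first claim.

The function $v=(w-w^m)\circ\pi$ is $\theta$-psh. The currents $\theta_k=\theta+\ddc\max(v,-k)$ have bounded potentials, and $Q(\theta_k)\le a_m$ off an analytic set. Mollify there, and use Bedford--Taylor continuity and Fatou's lemma. This gives
\[
a_m\theta_k^n-n\theta_k^{n-1}\wedge\chi\ge(a_m-Q(\theta_k))(\theta_k)_{ac}^n .
\]
Almost everywhere on $\{v>-k\}$ we have $(\theta_k)_{ac}=(\omega_w)_{ac}$. Integrate and let $k\to\infty$.
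\end{proof}

We also need Kiselman's attenuation of singularities \cite{Ki}. That it preserves the cone conditions was shown by Fang and Ma \cite{FM} for Demailly's global version, following an idea of Ross and Witt Nystr\"om. The version with suprema below is better suited to gluing.

\begin{lem}\label{kiselman}
(a) Let $v$ be psh in a chart with $Q(\ddc v)\le a$. For $0<t\le1$ put
\[
v^t(z)=\inf_{0<r\le\sqrt\epsilon}\Big(\sup_{|z_1-z|\le r}v(z_1)+\frac{r^2}\epsilon-t\log r\Big).
\]
On a smaller chart $v^t$ is psh, and $Q(\ddc v^t)\le a+o(1)$ as $\epsilon\to0$, uniformly in $t$.

(b) If $Q(\omega_w)\le a$ on $V$, then for small $\gamma>0$ there is an $\omega_0$-psh function $\hat w_\gamma=w^{[\gamma]}+O(1)$ with $Q(\omega_{\hat w_\gamma})\le a+C_0\gamma$. Here $C_0$ is independent of $\gamma$.
\end{lem}

\begin{proof}
(a) By a decreasing limit we may take $v$ smooth. By a uniform limit as $p\to\infty$ we may replace the first two terms by
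\[
G(z,s)=\frac1p\log\int_{|\xi|\le1}e^{pv(z+s\xi)}d\xi+\frac{|s|^2}\epsilon,\qquad s\in\mathbb C,\quad |s|=r .
\]
This function is smooth, and increasing and strictly convex in $\log r$. So $G-t\log r$ has a unique minimum in $r$, and it lies in $(0,\sqrt\epsilon)$. The complex Hessian of the minimum is the Schur complement $S(\ddc G)$, where $S(H)(X)=\min_{\dot s}H(X,\dot s)$.

Now $\ddc G$ dominates an average of the forms
\[
H_\xi(X,\dot s)=A_\xi(X+\dot s\xi)+|\dot s|^2/\epsilon,\qquad A_\xi=\ddc v(z+s\xi).
\]
We have $S(H_\xi)^{-1}=A_\xi^{-1}+\epsilon\,\xi\xi^*$, so $Q(S(H_\xi))\le a+O(\sqrt\epsilon)$. Since $S$ is concave and increasing, (a) follows.

(b) Apply (a) with $t=\gamma$ to the local potentials $w+g_i$. For a fixed $A$, a ball of radius $r$ in one chart contains the concentric ball of radius $r/A$ in another. So the functions $(w+g_i)^\gamma-g_i$ differ by at most $\gamma\log A+O(\sqrt\epsilon)$. In the same way they differ from $w^{[\gamma]}$ by a bounded amount. Take $\epsilon$ small and patch.
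\end{proof}

\section{The limit of the energy}

\begin{lem}\label{lower}
For every $\varphi\in\cH$ and $a\in\mathbb R$ we have $\cM(a)\le\int_V(a-\sigma_\varphi)_+\,\omega_\varphi^n$. In particular $\min\sigma_\varphi\le\zeta$.
\end{lem}

\begin{proof}
Put $\omega=\omega_\varphi$, and let $\theta$ be a K\"ahler form in a test class $L$. Write $\theta+[D]=\pi^*(\omega+\ddc s)$ with $s\le0$, and let $w\ge s$ be the envelope of Theorem D(4). For each competitor $w'$, the function $(w'-s)\circ\pi$ is $\theta$-psh. These functions are uniformly bounded above on a fixed open set, hence everywhere. So $(w-s)\circ\pi$ is a bounded $\theta$-psh function. With $\Omega=\omega+\ddc w$ we get
\[
\int\langle\Omega^n\rangle=L^n,\qquad\int\langle\Omega^{n-1}\rangle\wedge\chi=L^{n-1}\beta .
\]
Let $K=\{w=0\}$. By Theorem D(3) and D(4), $L^n=\int_K\omega^n$. Apply D(3) to $\omega+t\chi$ and compare coefficients in $t$. This shows that $\langle\Omega^{n-1}\rangle\wedge\chi=\omega^{n-1}\wedge\chi$ on $K$. Therefore $aL^n-nL^{n-1}\beta\le\int_K(a-\sigma_\varphi)\omega^n$.
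\end{proof}

To see that this bound is sharp, we apply the vanishing discount method of ergodic control to a twisted equation.

\begin{prop}\label{discount}
Let $a\ge\zeta$, $f=\cM(a)/\beta^n$ and $G(A)=Q(A)+f\chi^n/A^n$. There are $\varphi_j\in\cH$ and an $\omega_0$-psh function $w$ such that
\[
G(\omega_{\varphi_j})\ge a-o(1)\ \text{ uniformly on }V,\qquad G((\omega_w)_{ac})\le a\ \text{ a.e.}
\]
Consequently $\inf_\cH\int(a-\sigma)_+\omega_\varphi^n=\cM(a)$ for all real $a$. Also $\sup_\cH\min\sigma=\zeta$.
\end{prop}

\begin{proof}
The function $G$ is convex and decreasing. For $\epsilon>0$ consider the flow
\[
\p_t\varphi=-G(\omega_\varphi)-\epsilon\varphi,\qquad\varphi(0)=0 .
\]
The maximum principle gives $|\p_t\varphi|\le Ce^{-\epsilon t}$ and $\epsilon|\varphi|\le C$. So $G\le C$ and $\omega_\varphi\ge\chi/C$, and the coefficients $-G^{i\bar j}$ of the linearization are bounded.

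Apply the Laplacian of $\chi$ to the equation, drop the third order terms by convexity, and commute covariant derivatives. This gives
\[
(\p_t+G^{i\bar j}\p_i\p_{\bar j})\tr_\chi\omega_\varphi\le C\tr_\chi\omega_\varphi .
\]
So $\omega_\varphi$ is bounded on finite time intervals, and by Evans--Krylov theory the flow exists for all time. Stopping at a late time gives $\varphi_\epsilon\in\cH$ with $|G(\omega_{\varphi_\epsilon})+\epsilon\varphi_\epsilon|\le\epsilon$.

Along a sequence $\epsilon\to0$ we have $-\epsilon\sup\varphi_\epsilon\to a'$ and $\varphi_\epsilon-\sup\varphi_\epsilon\to w$ in $L^1$. Then $G(\omega_{\varphi_\epsilon})\ge a'-o(1)$ uniformly, and $G(\omega_{\varphi_\epsilon})\to a'$ in $L^1$. By mollification and Jensen's inequality, $G((\omega_w)_{ac})\le a'$ almost everywhere. In particular $a'\ge\zeta$ by Theorem B. Lemmas \ref{mass} and \ref{lower} now give
\[
f\beta^n\le\cM(a')\le\liminf_{\epsilon\to0}\int(a'-\sigma_{\varphi_\epsilon})_+\,\omega_{\varphi_\epsilon}^n\le f\beta^n .
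\]
So $\cM(a')=\cM(a)$, and hence $a'=a$. The same chain gives the infimum for $a\ge\zeta$. For $a<\zeta$ it is zero by monotonicity in $a$. The last assertion is the case $a=\zeta$, $f=0$.
\end{proof}

\begin{prop}\label{indep}
For convex $\Phi$, the functional $E_\Phi=\int\Phi(\sigma)\omega_\varphi^n$ decreases along every solution of (\ref{flow}) to $\inf_\cH E_\Phi$.
\end{prop}

\begin{proof}
By uniform approximation we may take $\Phi$ smooth. Since $\chi$ is closed, the divergence of $h$ is the gradient of $\sigma$. Integration by parts, as in \cite{Ch} for $\Phi(s)=s^2$, gives the first variation
\begin{equation}\label{var}
\delta_vE_\Phi=\int_V\Phi''(\sigma)\operatorname{Re}\langle\p\sigma,\p v\rangle_h\,\omega_\varphi^n .
\end{equation}
Taking $v=c-\sigma$ shows that $E_\Phi$ decreases. Taking also $\Phi(s)=s^2$ shows that $\int_0^\infty\!\int|\p\sigma|_h^2\,\omega_t^n\,dt$ is bounded in terms of the initial energy.

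Join two initial potentials by a segment and flow it, obtaining $\varphi^s(t)$ for $0\le s\le1$. Then $v=\p_s\varphi^s$ solves $\cL v=0$, and the same integration by parts gives
\[
\frac d{dt}\int v^2\omega_t^n=-2\int|\p v|_h^2\,\omega_t^n .
\]
The traces stay in a fixed bounded interval. So (\ref{var}) and the Cauchy--Schwarz inequality yield
\[
\int_0^\infty\big|E_\Phi(\varphi^1(t))-E_\Phi(\varphi^0(t))\big|\,dt<\infty .
\]
Thus all solutions have the same limit of $E_\Phi$, and this limit is at most the initial value of any of them.
\end{proof}

We can now prove the first part of Theorem \ref{main}, apart from the value of $\nu(\{\zeta\})$.

\begin{proof}
The measures $\nu_t=(\sigma_t)_*\omega_t^n$ are supported in a fixed compact interval. By Propositions \ref{discount} and \ref{indep}, $\int(a-s)_+d\nu_t(s)\to\cM(a)$ for every $a$. Differentiating twice in $a$, as distributions, gives $\nu_t\to\cM''$. Proposition \ref{indep} then gives the formula for every convex $\Phi$.
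\end{proof}

\section{Uniform $C^2$ estimate away from $Z$}

By Theorem B and Lemma \ref{bergman}, $\cS$ is nonempty, so $Z$ is a proper analytic set. Finitely many members of $\cS$ already cut out $Z$. Applying Lemma \ref{bergman} to their maximum gives a member of $\cS$ whose pole set is exactly $Z$.

The next estimates follow \cite{SW,Sz,Liu}. We need them for every member of $\cS$.

\begin{prop}\label{est}
For every $\psi\in\cS$ and every solution of (\ref{flow}) there are constants $A,C$ such that, for all $t$,
\[
\varphi(t)-\sup\varphi(t)\ge\psi-C,\qquad\tr_\chi\omega_t\le Ce^{-A\psi}.
\]
\end{prop}

\begin{proof}
Let $\psi\le0$ and $P(\omega_\psi)\le\zeta-\delta$. By Proposition \ref{discount} and Theorem A, some solution $\varphi^*$ has $\sigma^*\ge\zeta-\delta/2$ for all time. It suffices to prove the first estimate for $\varphi^*$.

Fix $t$ and put $\phi=\varphi^*-\sup\varphi^*$. Center a coordinate ball of fixed size at a minimum point of $\phi-\psi$, and put $v=\phi-\psi+\epsilon|z|^2$. The Alexandrov--Bakelman--Pucci estimate \cite[Proposition 11]{Sz} gives $\int_\Gamma\det D^2v\ge\epsilon^{2n}/C$. Here $\Gamma$ is a part of the lower contact set on which $v\le v(0)+\epsilon$; in particular it stays away from the poles of $\psi$.

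On $\Gamma$ we have $\omega_\phi\ge\omega_\psi-C\epsilon\chi$. So $P(\omega_\phi)\le\zeta-3\delta/4$ there, if $\epsilon$ is small in terms of $\delta$. Hence $\mu_1=Q-P\ge\delta/4$, which bounds $\omega_\phi$, and with it $\det D^2v$, on $\Gamma$. Therefore $|\Gamma|\ge1/C$. Since $\phi\le v(0)+\epsilon$ on $\Gamma$ and $\|\phi\|_{L^1}\le C$, we get $v(0)\ge-C$.

Next let $b(t)$ be the $\chi^n$-average of $\varphi^*(t)$, and put $B=\varphi-b-\psi$. Then $-C\le B\le C-\psi$ and $b'\le c-\zeta+\delta/2$. Choose a $\chi$-unitary frame in which $\omega_t$ is diagonal, with largest eigenvalue $\lambda_1$. Let $a_i$ be the diagonal entries of $\omega_\psi$. Then
\[
\cL B\ge\zeta-\frac\delta2+\sum_i\Big(\frac{a_i}{\lambda_i^2}-\frac2{\lambda_i}\Big)
\ge\zeta-\frac\delta2-\sum_{i\ge2}\frac1{a_i}-\frac2{\lambda_1}\ge\frac\delta2-\frac2{\lambda_1}.
\]
For large $A$, Theorem A shows that $\lambda_1\le8/\delta$ at any maximum point of $\log\tr_\chi\omega_t-AB$ with $t>0$. The second estimate follows.
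\end{proof}

\begin{cor}\label{cor}
The flow converges to $T$ in $C^\infty_{loc}(V\setminus Z)$. Every strict subsolution $w$ satisfies $w\le u+C$.
\end{cor}

\begin{proof}
We have $\omega_t\ge\chi/C$ by Theorem A. So the flow is uniformly parabolic on compact subsets of $V\setminus Z$. The Evans--Krylov and Schauder estimates, together with Theorem B, give the first claim. For the second, apply Proposition \ref{est} to $w^m\ge w-C_m$ and let $t\to\infty$.
\end{proof}

We now finish the proof of the first part of Theorem \ref{main}.

\begin{proof}
Smooth convergence gives $\nu(\{\zeta\})\ge\int_{V\setminus Z}T^n$. Conversely, for $a>\zeta$ take $w$ from Proposition \ref{discount}, and the classes $[\theta]$ attached to $w^m$. By the definition of $\zeta$ and Lemma \ref{mass},
\[
(a-\zeta)[\theta]^n\ge a[\theta]^n-n[\theta]^{n-1}\beta\ge\cM(a)-o(1)\ge(a-\zeta)\,\nu(\{\zeta\})-o(1).
\]
Fix $\psi\in\cS$ and $s\in(0,1)$. If $a$ is close to $\zeta$ and $m$ is large, then $(1-s)w^m+s\psi$ is a strict subsolution. By Corollary \ref{cor} and Theorem D(1), $\int_{V\setminus Z}T^n\ge(1-s)^n[\theta]^n$. Let $m\to\infty$ and then $s\to0$.
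\end{proof}

\section{Blow-up at every point of $Z$}

Let $\tilde\chi\in\beta$ be any K\"ahler form, possibly $\chi$ itself. Let $\tilde T=\omega_{\tilde u}$ be its current from Theorem B, with $\sup\tilde u=0$. The set $Z$ and the function $u$ still refer to $\chi$. Fix $\psi\in\cS$ with pole set $Z$, $\sup\psi=0$ and $P(\omega_\psi)\le\zeta-\delta$.

\begin{theo}\label{blow}
There is no open set meeting $Z$ on which $\tilde T\le C\chi$.
\end{theo}

We begin with two lemmas.

\begin{lem}\label{compare}
For every $\gamma>0$ we have $\tilde u^{[\gamma/2]}\le u^{[\gamma]}+C_\gamma$.
\end{lem}

\begin{proof}
Write $\pi^*\omega_{\tilde u^m}=\theta+[D]$. Choose a K\"ahler form $\kappa$ with $\kappa+[E]=\pi^*\omega_e$, where $E\ge0$ and $e$ is $\omega_0$-psh with $\sup e=0$. For $s>0$,
\[
Q_{\tilde\chi+s^2\kappa}(\theta+s\kappa)\le\zeta+ns+o(1).
\]
By Theorem C, the class of $\theta+s\kappa$ contains a K\"ahler form $\theta'$ with $Q_\chi(\theta')\le\zeta+2ns+o(1)$. Push forward $(\theta'+[D]+s[E])/(1+s)$. We obtain a function $w\ge\tilde u+se-C$ with $Q_\chi(\omega_w)\le\zeta+Cs+o(1)$.

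Given $s_1>0$, take $s\le s_1$ small and $m$ large. Then $(1-s_1)w+s_1\psi$ is a strict subsolution, so $u\ge\tilde u+s_1(e+\psi)-C$ by Corollary \ref{cor}. Average over balls and use (\ref{doubling}). This gives $u_r\ge\tilde u_r+C's_1\log r-C$, where $C'$ depends only on $(V,\omega_0)$. Take $C's_1\le\gamma/2$.
\end{proof}

\begin{lem}\label{scale}
Fix $\gamma,K>0$. Suppose that $\rho\in(0,1]$ satisfies
\begin{equation}\label{near}
u_\rho(x)-2\gamma\log\rho\le u^{[2\gamma]}(x)+K .
\end{equation}
If $\dist(x,x')\le K\rho$ and $u^{[\gamma/2]}(x')>-\infty$, then with $C=C(\gamma,K)$
\[
u^{[\gamma]}(x')\le u^{[2\gamma]}(x)+C,\qquad u^{[\gamma/2]}(x')-u^{[\gamma]}(x')\le\frac\gamma2\log\rho+C .
\]
\end{lem}

\begin{proof}
By (\ref{doubling}) and (\ref{near}),
\[
u^{[\gamma]}(x')\le u_\rho(x)-\gamma\log\rho+C\le u^{[2\gamma]}(x)+\gamma\log\rho+C .
\]
This gives the first inequality. Choose $r$ with $u_r(x')-\gamma\log r\le u^{[\gamma]}(x')+1$. Then $u^{[\gamma/2]}(x')-u^{[\gamma]}(x')\le\frac\gamma2\log r+1$. If $r\ge\rho$, then
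\[
u^{[\gamma]}(x')\ge u_r(x)-\gamma\log r-C\ge u^{[2\gamma]}(x)+\gamma\log r-C .
\]
Comparing the two displays gives $r\le C\rho$ in all cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{blow}]
Suppose that $\tilde T\le C\chi$ on an open set $U$ meeting an irreducible component $Y$ of $Z$, and let $k=\dim Y$. Then $\tilde u$ is locally bounded on $U$. We will construct a strict subsolution that is finite at some point of $Y$. By Lemma \ref{bergman}, this contradicts the definition of $Z$.

If $k=0$, let $g$ be a local potential of $\omega_0$, and replace $\psi$ near $Y$ by $\max(\psi,A|z|^2-g-L)$ with $L\gg A\gg1$. So assume $k\ge1$.

Let $\mu:V_1\to V$ be an embedded resolution of $Y$, with centers over its singular locus, and let $Y_1$ be the strict transform. Let $W$ be the preimage of the union of $\operatorname{Sing}Y$ and the other components of $Z$. We suppress $\mu^*$ from the notation. Choose a K\"ahler form $\kappa$ on $V_1$ and a function $e\le0$, with analytic singularities exactly along $W$, such that $\omega_0+\ddc e\ge\kappa$. Put $d=\min(1,\dist(\cdot,Y_1))$. The \L ojasiewicz inequality gives $\psi\ge N(\log d+e)-C$ on $V_1$.

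\medskip
\emph{Step 1: a global strict subsolution close to $u$.}
Take $\hat u_\gamma\le0$ from Lemma \ref{kiselman}(b). For small $\gamma$ put
\[
\eta=(2C_0+1)\gamma/\delta,\qquad\Psi=(1-\eta)\hat u_{2\gamma}+\eta\psi .
\]
Then, with $M\ge1$ independent of $\gamma$,
\begin{equation}\label{Psi}
P(\omega_\Psi)\le\zeta-\gamma,\qquad\Psi\ge u^{[2\gamma]}+M\gamma(\log d+e)-C_\gamma .
\end{equation}

\emph{Step 2: room on $Y$.}
For small $s>0$ put $\omega_1=\omega_0+s\kappa$, $\chi_1=\chi+s^2\kappa$ and $\tilde\chi_1=\tilde\chi+s^2\kappa$. We claim that there is $\delta_1>0$, independent of $s$ and $\gamma$, and an $\omega_1$-psh function $R_0$ on $Y_1$ with
\begin{equation}\label{R0}
Q_{\chi_1}(\omega_1+\ddc R_0)\le\zeta-4\delta_1\quad\text{on }Y_1,\qquad R_0\le u^{[\gamma]}+C .
\end{equation}

Let $v=\tilde u|_{Y_1}\not\equiv-\infty$. On $Y_1$ we have $Q_{\tilde\chi_1}(\omega_1+\ddc v)\le\zeta+ns$. Over $U$, restriction to $Y$ discards at least one inverse eigenvalue of $\tilde T$, and these are bounded below there. So, by mollification, the bound improves by a fixed positive amount on a fixed open subset of $Y_1\setminus W$.

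Lemma \ref{mass}, applied on $Y_1$, now gives for large $m$ a test class $L=\pi^*[\omega_1]-[D']$ with
\[
kL^{k-1}[\tilde\chi_1]/L^k\le\zeta-5\delta_1 .
\]
Here $D'$ dominates the divisor of $v^m$, and $\delta_1$ is independent of $m$ and of small $s$. Note that $[\tilde\chi_1]=[\chi_1]$. Apply Theorem B(1) on this modification, to $L$ and a small K\"ahler perturbation of $\pi^*\chi_1$. It gives a positive current in $L$ with $Q_{\chi_1}\le\zeta-4\delta_1$. Add $[D']$ and push forward. The resulting potential satisfies $R_0\le v^m+C$. For $2k/m\le\gamma/2$ we have
\[
v^m\le\tilde u^{[\gamma/2]}+C\le u^{[\gamma]}+C
\]
by Lemmas \ref{bergman} and \ref{compare}, since $\mu$ is Lipschitz. This proves (\ref{R0}).

We now fix $s$, small compared with $\delta_1$.

\medskip
\emph{Step 3: deepening the poles.}
The functions $w_\gamma=\hat u_\gamma|_{Y_1}$ are $\omega_1$-psh, and are not identically $-\infty$ by Lemma \ref{compare}. Their masses are at least $\int_{Y_1}(s\kappa)^k$, and are monotone in $\gamma$ by Theorem D(1). Therefore
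\[
m(w_{\gamma/2})/m(w_\gamma)\to1\qquad\text{as }\gamma\to0 .
\]
Fix $\lambda\in(0,1)$ with $(\zeta-4\delta_1)/(1-\lambda)\le\zeta-3\delta_1$, and put $b=8M/\lambda$. For all small $\gamma$, Theorem D(2) gives an $\omega_1$-psh function $w'\le w_\gamma+b(w_{\gamma/2}-w_\gamma)+C$. Then $R=(1-\lambda)R_0+\lambda w'$ satisfies, almost everywhere on $Y_1$,
\[
Q_{\chi_1}(\omega_1+\ddc R)\le\zeta-3\delta_1,\qquad R\le u^{[\gamma]}+8M\big(u^{[\gamma/2]}-u^{[\gamma]}\big)+C .
\]
Put $t_0=2M\gamma$. For $z\in V_1$ and $r\ge2d(z)$, let $R^*(z,r)$ be the supremum of $R$ on $Y_1\cap B(z,r)$. Lemma \ref{scale} gives the key estimate: if $\rho\ge d(z)$ satisfies (\ref{near}) at $x=\mu(z)$, then
\begin{equation}\label{key}
R^*(z,2\rho)-2t_0\log\rho\le u^{[2\gamma]}(x)+C .
\end{equation}

\emph{Step 4: local extensions.}
Cover $Y_1$ by finitely many charts $U_i$, each relatively compact in a larger chart with coordinates $(z',z'')$ in which $Y_1=\{z''=0\}$. Choose cutoffs $\theta_i$ as in Section 2, adapted to a neighborhood of $Y_1$. Let $g_i$ be local potentials of $\omega_1$, and put $v_i(z')=R(z')+g_i(z',0)$. With $v_i^t$ as in Lemma \ref{kiselman}(a) and $q=|z''|^{1/2}$, define
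\[
S_i(z)=\sup_{t_0\le t\le2t_0}\big\{v_i^t(z')+(t-t_0)\log q\big\}+A_1|z''|^2-g_i(z).
\]
Take $A_1$ large, then $\epsilon$ and $d_0$ small. Then $Q_{\chi_1}(\omega_1+\ddc S_i)\le\zeta-2\delta_1$ on $\{d<2d_0\}$. By the minimax theorem, the supremum in $S_i$ equals $\inf_{0<r\le\sqrt\epsilon}H_i(r)$, where
\begin{align*}
H_i(r)&=H_i^0(r)+t_0\log\max(r,q),\\
H^0_i(r)&=\sup_{|y-z'|\le r}v_i(y)+\frac{r^2}\epsilon-2t_0\log r .
\end{align*}
Both functions are convex in $\log r$. The formula also shows that $S_i$ is upper semicontinuous.

There is a constant $A_2\ge2$, depending only on the charts, with the following property. For $r\ge A_2d(z)$, the ball of radius $r/A_2$ about $z'$ in chart $j$ lies in the ball of radius $r$ about $z'$ in chart $i$. Shrink $d_0$ so that $2A_2d<\min(q,\sqrt\epsilon)$ when $0<d<2d_0$. Testing $r=A_2d$ gives, for every $j$,
\begin{equation}\label{upper}
S_j(z)\le R^*(z,2d)-2t_0\log d+M\gamma\log d+C .
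\end{equation}

At a point $z\in U_i$ with $0<d<2d_0$, one of two things happens.

(i) $H_i$ attains its infimum at some $r\ge A_2d$. Testing $r/A_2$ in chart $j$ gives
\[
S_j\le S_i+Ct_0+O(\sqrt\epsilon+d_0+A_1d_0^2)\le S_i+\tau .
\]
Here $\tau=C_1\gamma$ with $C_1$ independent of $\gamma$, once $\epsilon$ and $d_0$ are small enough.

(ii) $H_i$ is nondecreasing on $[A_2d,\sqrt\epsilon]$. On $[A_2d,2A_2d]$ it differs from $H_i^0$ by a constant. So the convex function $H^0_i$ is also nondecreasing on all of $[A_2d,\sqrt\epsilon]$. By (\ref{doubling}) for $R$, this gives
\begin{equation}\label{steep}
R^*(z,2d)-2t_0\log d\le R^*(z,2\rho)-2t_0\log\rho+C\qquad\text{for all }\rho\in[d,1].
\end{equation}

Put $\hat S_i=S_i+2\tau\theta_i+2se$. We now fix $\gamma$ so small that Step 3 applies, $2\tau\ddc\theta_i\ge-s\kappa$, $M\gamma\le2s$ and $\gamma\le\delta_1$. Then
\[
\omega_0+\ddc\hat S_i\ge\omega_1+\ddc S_i-2s\omega_0\ge(1-Cs)(\omega_1+\ddc S_i),
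\]
where $C$ depends only on $(V,\omega_0,\chi)$. By our choice of $s$, $Q_\chi(\omega_0+\ddc\hat S_i)\le\zeta-\delta_1$.

\medskip
\emph{Step 5: gluing.}
Work on $V_1\setminus(Y_1\cup W)=V\setminus Z$, where $u$ is smooth. There the infimum defining $u^{[2\gamma]}$ is attained, and $u^{[2\gamma]}$ is continuous. Let $\cA$ be the set of points having a minimizing radius $\rho\ge d$, and $\cB$ the set of points having a minimizing radius $\rho\le d$. These sets are closed and cover $V\setminus Z$.

We claim that, for all $j$ with $z\in\overline{U_j}$,
\begin{equation}\label{dom}
S_j(z)\le u^{[2\gamma]}+M\gamma\log d+C
\end{equation}
at every point $z\in\cA$ with $d<2d_0$ of one of the following three kinds.
\begin{itemize}
\item $z\in\cB$. Then $d$ lies between two minimizing radii. Since $u_r$ is convex in $\log r$ up to a bounded error, $\rho=d$ satisfies (\ref{near}). Combine (\ref{key}) and (\ref{upper}).
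\item Case (ii) holds at $z$ for some $i$. Combine (\ref{key}), (\ref{upper}) and (\ref{steep}).
\item $d\ge d_0/2$. Then a minimizing radius is at least $d_0/2$, so $u^{[2\gamma]}$ and $\log d$ are both bounded below.
\end{itemize}
By (\ref{Psi}), (\ref{dom}) and semicontinuity, we can choose a constant $L$ such that $\hat S_j<\Psi+L$ near all these points. Define
\[
\Xi=\begin{cases}\max\big(\Psi+L,\ \max_{i:\,z\in U_i}\hat S_i\big)&\text{on }\cA\cap\{d<d_0\},\\ \Psi+L&\text{elsewhere on }V\setminus Z.\end{cases}
\]
The two definitions agree near the boundary of $\cA\cap\{d<d_0\}$, which consists of points of the first and third kinds. Near $\p U_j$ the term $\hat S_j$ can be omitted. To see this, choose $i$ with $\theta_i=0$ nearby. In case (i) we have $\hat S_j\le\hat S_i$, and in case (ii) we have $\hat S_j<\Psi+L$.

So $\Xi$ is locally a finite maximum of functions with $P\le\zeta-\gamma$. It is bounded above, and therefore extends to a strict subsolution on $V$.

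Finally, $u^{[\gamma]}\ge\tilde u-C$ is locally bounded over $U$. A minimizing radius for $u^{[2\gamma]}$ satisfies $\gamma\log(1/\rho)\le u^{[2\gamma]}-u^{[\gamma]}$, so it is locally bounded below there. Hence $\cA$ contains all points of $V\setminus Z$ near a given point of $Y_1\setminus W$ over $U$. At these points $\Xi\ge v_i^{t_0}(z')-C\ge v_i(z')-C$. By upper semicontinuity, $\Xi$ is finite at some point of $Y$. This is the desired contradiction.
\end{proof}

We can now prove the second part of Theorem \ref{main}.

\begin{proof}
By Corollary \ref{cor}, $\tilde T$ is smooth off the set $\tilde Z$ attached to $\tilde\chi$. So Theorem \ref{blow} gives $Z\subset\tilde Z$, and by symmetry $Z=\tilde Z$. Clearly $Z$ does not depend on $\omega_0\in\alpha$.

With $\tilde\chi=\chi$, Theorem \ref{blow} shows that $T$ is not smooth near any point of $Z$. If $\sup_U\tr_\chi\omega_t$ stayed bounded along a sequence $t\to\infty$, then $T\le C\chi$ on $U$, so $U$ would miss $Z$.
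\end{proof}

\section{A limit space which is not a modification}

Let $V^\circ=(\mathbb C^2\setminus0)\times(\mathbb C^2\setminus0)$. Let $V$ be the closure of its image under
\[
(z_1,z_2)\mapsto([z_1],[z_2],[1:z_1:z_2])\in\mathbb P^1\times\mathbb P^1\times\mathbb P^4 .
\]
This is a toric $\mathbb P^2$-bundle over $\mathbb P^1\times\mathbb P^1$. Put $y_i=\log|z_i|^2$ and $\Lambda=\log(1+e^{y_1}+e^{y_2})$. For a small fixed $\epsilon>0$ set
\[
\omega_0=\ddc(y_1+y_2+\epsilon\Lambda),\qquad\chi=\ddc q,\qquad q=y_1+y_2+b\Lambda,\qquad b=\tfrac3{10}\epsilon^2 .
\]
By uniqueness, $T$ is invariant under $U(2)\times U(2)$. The set $Z$ depends only on the classes, so it is invariant under $GL_2\times GL_2$ and misses the orbit $V^\circ$. Thus $T=\ddc p(y)$ on $V^\circ$, with $p$ smooth and strictly convex, and
\begin{equation}\label{ode}
\frac{q_1}{p_1}+\frac{q_2}{p_2}+p^{ij}q_{ij}=\zeta .
\end{equation}
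Let $K$ be the closure of $\nabla p(\mathbb R^2)$. It is a convex subset of the triangle $\Delta=\{x_i\ge1,\ x_1+x_2\le2+\epsilon\}$. Put $f(x)=1/x_1+1/x_2$. By (\ref{ode}), $f<\zeta$ on $\nabla p(\mathbb R^2)$.

\begin{lem}\label{arc}
For small $\epsilon$, the set $\Gamma=\Delta\cap\{f=\zeta\}$ is a nontrivial arc joining the sides $x_1=1$ and $x_2=1$ of $\Delta$, and $\Gamma\subset\p K$.
\end{lem}

\begin{proof}
Put $s=\log(e^{y_1}+e^{y_2})$, $\vartheta_i=e^{y_i-s}$ and $v=be^s/(1+e^s)$. Consider potentials $x\cdot y+g(s)$, and write $\tau=g'(s)$. The four eigenvalues of $\chi$ with respect to the corresponding form are
\[
\frac{1+v\vartheta_1}{x_1+\tau\vartheta_1},\qquad\frac{1+v\vartheta_2}{x_2+\tau\vartheta_2},\qquad\frac v\tau,\qquad\frac{dv}{d\tau}.
\]

For $\omega_0$ we have $x=(1,1)$ and $v=b\tau/\epsilon$, so $\sigma=2-\tau+\frac35\epsilon+O(\epsilon^2)$. The volume form pushes forward to a multiple of $x_1x_2\,dx$ on $\Delta$, so the average of $\tau$ is $\frac23\epsilon+O(\epsilon^2)$. Hence $\zeta\le c=2-\frac1{15}\epsilon+O(\epsilon^2)$.

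Next take $x=(1,1)$ and $v=\tau^2/4+\epsilon\tau/20$. This relation is a diffeomorphism $[0,\epsilon]\to[0,b]$, so it defines a smooth K\"ahler metric in $\alpha$. Its trace is $2-\tau/4+\epsilon/10+O(\epsilon^2)$. By Lemma \ref{lower}, $\zeta\ge2-\frac3{20}\epsilon+O(\epsilon^2)$.

On $\Delta$ we have $f=2-(x_1+x_2-2)+O(\epsilon^2)$. So $\Gamma$ is an arc as claimed, and it lies in $\{0<x_1+x_2-2<\epsilon/5\}$.

Now let $x\in\Delta$ satisfy $x_1+x_2-2\le\epsilon/5$ and $f(x)<\zeta$. Take $v=\frac{15}{32}\tau^2$, so that $0<\tau<\frac45\epsilon$. The gradient of $x\cdot y+g(s)$ lies in $\Delta$, so this potential defines a positive current in $\alpha$. The smallest eigenvalue is $v/\tau$. Therefore
\[
P\le f(x)-(1-O(\epsilon))\tau+\tfrac{15}{16}\tau\le f(x)<\zeta .
\]
By Corollary \ref{cor}, $p\ge x\cdot y+g(s)-C$. The function $g$ is bounded below, since $\tau=O(e^{s/2})$ as $s\to-\infty$. Hence $x\in K$. Taking limits gives $\Gamma\subset K$, and we know that $K\subset\{f\le\zeta\}$.
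\end{proof}

At an interior point $x$ of $\Gamma$, the outer normal of $K$ is $e(x)=-(x_1^{-2},x_2^{-2})$. Its direction turns strictly as $x$ moves. The point $x$ is the only maximizer of $x'\mapsto x'\cdot e(x)$ on $K$, so
\begin{equation}\label{ray}
\nabla p(te(x))\to x\qquad\text{as }t\to\infty .
\end{equation}
Fix a compact subarc $\Gamma'$ in the interior of $\Gamma$. Let $\Sigma$ be the sector swept out by the rays through $e(x)$, $x\in\Gamma'$.

\begin{lem}\label{hess}
$D^2p$ is bounded on $\Sigma$.
\end{lem}

\begin{proof}
Work on the quadrant $\Omega=\{y_1,y_2<0\}$, and let constants depend on $\epsilon$. Put $A=D^2p$, $B=D^2q$, $h=A^{-1}BA^{-1}$ and
\[
\cD w=\sum_i\frac{q_i}{p_i^2}w_i+h^{ij}w_{ij},\qquad E=\tr(A^{-1}B)+e^{y_1}+e^{y_2}.
\]
On $\Omega$ the matrix $B$ is comparable to $\operatorname{diag}(e^{y_1},e^{y_2})$. Its first two derivatives lie between $-CB$ and $CB$. The functions $q_i-1$ and their derivatives are $O(e^{y_1}+e^{y_2})$. We compute $\cD$ on three functions.

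First, let $\xi$ be a unit vector, and put $N=p_{\xi\xi}$, $A'=\p_\xi A$ and $\mathcal T=\tr(A^{-1}A'A^{-1}A'A^{-1}B)$. Differentiate (\ref{ode}) twice along $\xi$. The terms quadratic in derivatives of $p$ are $2\mathcal T+2\sum q_ip_{i\xi}^2/p_i^3$, and they absorb the mixed terms by Cauchy--Schwarz. We obtain $\cD N\ge\frac32\mathcal T-CE$. Since $\nabla N=A'\xi$, we also have $h^{ij}N_iN_j\le N\mathcal T$. The function $H=\log\log(N+9)$ has $0<H'\le1$ and $-H''/H'\le3/(2N)$. Therefore
\[
\cD H\ge-CE .
\]

Second, let $w=e^{y_1/2}+e^{y_2/2}$. Since $h^{ii}\ge e^{y_i}(p^{ii})^2/C$,
\[
\cD w\ge\frac1C\sum_ie^{y_i/2}\big(1+e^{y_i}(p^{ii})^2\big)\ge\frac EC .
\]

Third, let $x\in K$. By (\ref{ode}) and the inequality $x_i/p_i^2\ge2/p_i-1/x_i$,
\[
\cD(p-x\cdot y)=\zeta-\sum\frac{q_ix_i}{p_i^2}\le2\tr(A^{-1}B)-\zeta+\sum\frac{q_i}{x_i}\le CE .
\]

Fix $x^1$ in the interior of $K$. For $x\in\Gamma'$, $0<\eta\le1$ and a large fixed $C_2$, the function
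\[
H+C_2w-(p-x\cdot y)-\eta(p-x^1\cdot y)
\]
is thus a subsolution of $\cD$. Proposition \ref{est} and the \L ojasiewicz inequality give $\log N\le C(1+|y|)$, so $H=o(|y|)$. Moreover $p=\max_{x'\in K}x'\cdot y+o(|y|)$. Hence our function tends to $-\infty$ at infinity.

On $\p\Omega$ we have $p-x\cdot y\ge|y|/C-C$, because $K$ contains the endpoints of $\Gamma$. So the function is bounded above on $\p\Omega$, uniformly in $x$ and $\eta$. By the maximum principle, and letting $\eta\to0$, we get $H\le p-x\cdot y+C$ on $\Omega$. On the ray through $e(x)$ we have $p-x\cdot y\le p(0)$. This bounds $N$ on $\Sigma$.
\end{proof}

Finally, we prove the third part of Theorem \ref{main}.

\begin{proof}
Let $x^0$ be an interior point of $\Gamma'$. If $\nabla p(y^k)\to x^0$, then $|y^k|\to\infty$. By monotonicity of $\nabla p$, every limiting direction of $y^k$ is an outer normal of $K$ at $x^0$. So $x^0$ has a neighborhood $\mathcal N$ with $(\nabla p)^{-1}(\mathcal N)\subset\Sigma$.

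The metric $T$ dominates a multiple of $p_{ij}dy_idy_j=p^{ij}dx_idx_j$, where $x=\nabla p$. By Lemma \ref{hess}, every smooth function of $x$ with compact support in $\mathcal N$ is Lipschitz on $(V^\circ,T)$. Distances in $V\setminus Z$ between points of $V^\circ$ can be computed with paths in $V^\circ$, since the complement has real codimension at least two.

Fix unit vectors $a_1,a_2\in\mathbb C^2$. For $x\in\Gamma'\cap\mathcal N$ consider the curve
\[
\gamma_x(t)=\big(e^{te_1(x)/2}a_1,\ e^{te_2(x)/2}a_2\big).
\]
By (\ref{ray}), for $x\ne x'$ the $T$-distance between $\gamma_x(t)$ and $\gamma_{x'}(t)$ stays bounded away from zero as $t\to\infty$.

Suppose that the completion is a modification $\tilde V$. By Hironaka's Chow lemma \cite{Hi}, $\tilde V$ is dominated by the blow-up of a nonzero coherent ideal. We may assume that, off the zero set of this ideal, the identification of $\tilde V$ with the completion is the projection to $V$. Choose $a_1,a_2$ so that the ideal does not vanish identically on the plane $\{(w_1a_1,w_2a_2)\}$.

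All the curves $\gamma_x$ lie in this plane and tend in $V$ to its point $w=0$. Let $f_1,\dots,f_l$ generate the ideal near that point, and expand the vector $(f_1,\dots,f_l)$ as a power series in $w_1,w_2$. Its Newton polygon has finitely many vertices. So for all $x$ in some open subarc of $\Gamma'\cap\mathcal N$, one and the same monomial dominates along $\gamma_x$. For these $x$ the limit of $[f_1:\dots:f_l]$ along $\gamma_x$ is the same.

The corresponding curves therefore converge to a single point of $\tilde V$, and their mutual distances tend to zero. This is a contradiction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{GC} G. Chen, The $J$-equation and the supercritical deformed Hermitian--Yang--Mills equation, Invent. Math. 225 (2021).
\bibitem{Ch} X. X. Chen, A new parabolic flow in K\"ahler manifolds, Comm. Anal. Geom. 12 (2004).
\bibitem{CT} T. Collins and V. Tosatti, K\"ahler currents and null loci, Invent. Math. 202 (2015).
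\bibitem{DDL1} T. Darvas, E. Di Nezza and C. H. Lu, Monotonicity of nonpluripolar products and complex Monge--Amp\`ere equations with prescribed singularity, Anal. PDE 11 (2018).
\bibitem{DDL2} T. Darvas, E. Di Nezza and C. H. Lu, The metric geometry of singularity types, J. Reine Angew. Math. 771 (2021).
\bibitem{DMS} V. Datar, R. Mete and J. Song, Minimal slopes and bubbling for complex Hessian equations, arXiv:2312.03370.
\bibitem{DP} V. Datar and V. Pingali, A numerical criterion for generalised Monge--Amp\`ere equations on projective manifolds, Geom. Funct. Anal. 31 (2021).
\bibitem{De} J.-P. Demailly, Regularization of closed positive currents and intersection theory, J. Algebraic Geom. 1 (1992).
\bibitem{DNT} E. Di Nezza and S. Trapani, Monge--Amp\`ere measures on contact sets, Math. Res. Lett. 28 (2021).
\bibitem{Do} S. K. Donaldson, Moment maps and diffeomorphisms, Asian J. Math. 3 (1999).
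\bibitem{FM} H. Fang and B. Ma, The $J$-null locus and local regularity of weak solutions of the semistable $J$-equation, arXiv:2609.26340.
\bibitem{Hi} H. Hironaka, Flattening theorem in complex-analytic geometry, Amer. J. Math. 97 (1975).
\bibitem{Ki} C. O. Kiselman, The partial Legendre transformation for plurisubharmonic functions, Invent. Math. 49 (1978).
\bibitem{LS} M. Lejmi and G. Sz\'ekelyhidi, The $J$-flow and stability, Adv. Math. 274 (2015).
\bibitem{Liu} J. Liu, The $J$-equation at the birational minimal slope, arXiv:2609.28411.
\bibitem{So} J. Song, Nakai--Moishezon criterions for complex Hessian equations, arXiv:2012.07956.
\bibitem{SW} J. Song and B. Weinkove, On the convergence and singularities of the $J$-flow with applications to the Mabuchi energy, Comm. Pure Appl. Math. 61 (2008).
\bibitem{Sz} G. Sz\'ekelyhidi, Fully non-linear elliptic equations on compact Hermitian manifolds, J. Differential Geom. 109 (2018).
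\bibitem{We} B. Weinkove, On the $J$-flow in higher dimensions and the lower boundedness of the Mabuchi energy, J. Differential Geom. 73 (2006).
\bibitem{WN} D. Witt Nystr\"om, Monotonicity of non-pluripolar Monge--Amp\`ere masses, Indiana Univ. Math. J. 68 (2019).
\end{thebibliography}

\end{document}
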